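\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\title{\bf Anosov systems preserving a rigid geometric structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\tM}{\widetilde M}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}\par\nopagebreak\smallskip}
\newcommand{\stat}[2]{\par\medskip{\bf #1} {\it #2}\par\medskip}
\newcommand{\pf}{{\it Proof.} }
\newcommand{\fin}{\ $\square$\par\medskip}

\begin{document}
\maketitle

{\bf Abstract}--{\it We prove that a $C^\infty$ Anosov diffeomorphism of an infranilmanifold which preserves a rigid geometric structure is $C^\infty$ conjugate to an affine map. Nothing is assumed about its stable and unstable distributions. This establishes the conjecture of D'Ambra and Gromov for all known Anosov diffeomorphisms. The same conclusion holds for a transitive Anosov diffeomorphism of any closed manifold, provided that the fundamental group has no free subgroup of rank two, or that one of the two distributions is smooth. We also show that a rigid structure preserved by a transitive Anosov flow or diffeomorphism is locally homogeneous everywhere, and that a five dimensional Anosov flow preserving a pseudo-Riemannian metric always has smooth distributions.}\\\\
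1. Introduction\\
2. Preliminaries

2.1. Notations and Gromov's theorem

2.2. Proof of Theorem 3\\
3. The homogeneous model of a diffeomorphism

3.1. Developing maps

3.2. Properness of the leaves\\
4. The case of a fundamental group without free subgroups

4.1. Preparations

4.2. Proof of Theorem 1\\
5. The case of one smooth distribution

5.1. Preparations

5.2. $\dim\F>0$

5.3. $\dim\F=0$\\
6. Geometric Anosov flows

6.1. Dimension five

6.2. Dimension seven\\
7. Appendix

\head{1. Introduction}

Let $M$ be a closed connected $C^\infty$ manifold. By an {\it Anosov system} $\phi_t$ on $M$ we mean either a $C^\infty$ Anosov flow ($t\in\R$) or the iterates of a $C^\infty$ Anosov diffeomorphism $f$ ($t\in\Z$). Its strong unstable and strong stable distributions are denoted by $E^+$ and $E^-$. As a rule they are merely H\"older continuous.

We call $f$ {\it algebraic} if it is $C^\infty$ conjugate to an affine map of an infranilmanifold. An algebraic diffeomorphism preserves a linear connection. Connections are examples of {\it rigid geometric structures} in the sense of Gromov {\bf [Gr]}, and so are pseudo-Riemannian metrics, projective structures, and conformal structures in dimension at least three. All structures in this paper are $C^\infty$ and of algebraic type (see Subsection 2.1). The following problem is the Anosov case of the program of D'Ambra and Gromov {\bf [DG]}, and usually goes by their names.

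\stat{Conjecture.}{An Anosov diffeomorphism which preserves a rigid geometric structure is algebraic.}

The earlier results that we know all require some control of $E^+$ and $E^-$. Benoist and Labourie {\bf [BL]} proved the conjecture for transitive $f$, when the structure is a connection and both $E^+$ and $E^-$ are $C^\infty$. Feres {\bf [Fe1]} treated invariant connections of volume preserving diffeomorphisms under a pinching condition. For flows, the classifications of Benoist, Foulon and Labourie {\bf [BFL]} in the contact case and of Fang {\bf [Fa1]} in dimension five also suppose that $E^+$ and $E^-$ are $C^\infty$. The analogous problem for expanding maps is studied in {\bf [Fa2]}.

Our main result needs no hypothesis on the distributions, on the spectrum, or on invariant volumes.

\stat{Theorem 1.}{Let $f$ be a transitive Anosov diffeomorphism of $M$ preserving a rigid geometric structure. If $\pi_1(M)$ contains no free group of rank two (for example, if it is amenable), then $f$ is algebraic.}

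By the work of Franks and Manning ({\bf [Fk]}, {\bf [Ma]}), Anosov diffeomorphisms of infranilmanifolds are transitive. So we get the following

\stat{Corollary.}{An Anosov diffeomorphism of a torus, or of any infranilmanifold, is algebraic if and only if it preserves a rigid geometric structure.}

Every known Anosov diffeomorphism is topologically conjugate to an affine map of an infranilmanifold, and the conjecture of Franks and Smale says that there is no other. Thus Theorem 1 applies to all known examples, and it shows that the conjecture of D'Ambra and Gromov follows from this purely topological one.

When nothing is known about $\pi_1(M)$, we extend the theorem of Benoist and Labourie in two directions: one smooth distribution is enough, and the connection may be replaced by any rigid structure.

\stat{Theorem 2.}{Let $f$ be a transitive Anosov diffeomorphism of $M$ preserving a rigid geometric structure. If $E^+$ or $E^-$ is $C^\infty$, then $f$ is algebraic.}

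We do not obtain the conjecture in full. The cases left open are that of a non-transitive $f$, and that in which $\pi_1(M)$ contains a free group of rank two while neither distribution is smooth. A diffeomorphism of either kind would contradict the conjecture of Franks and Smale.

Gromov's open-dense orbit theorem gives local homogeneity only on an open dense subset. Whether this subset is the whole manifold is a classical question (see {\bf [DG]} and {\bf [Fr]}). Our first step answers it for Anosov systems.

\stat{Theorem 3.}{A rigid geometric structure preserved by a transitive Anosov flow or diffeomorphism is locally homogeneous on all of $M$. Moreover, every germ of Killing field on the universal cover extends to a global Killing field.}

Following {\bf [Fa1]}, an Anosov flow is said to be {\it geometric} when it preserves a $C^\infty$ pseudo-Riemannian metric. For such flows, the smoothness of the distributions is automatic in dimension five, but not in general.

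\stat{Theorem 4.}{(i) Every geometric Anosov flow of dimension five has $C^\infty$ distributions.\\
(ii) There is a geometric Anosov flow of dimension seven whose stable distribution is not Lipschitz.}

So the classification of {\bf [Fa1]} holds for all geometric Anosov flows of dimension five. Up to finite covers, they are the constant time suspensions of symplectic hyperbolic automorphisms of $\mathbb{T}^4$, and the geodesic flows of three-manifolds of constant negative curvature, reparametrized by a closed $1$-form.

The strategy of building a homogeneous model from Gromov's theorem is that of {\bf [BFL]} and {\bf [BL]}. In those papers the Killing fields preserve $E^+$ and $E^-$, which is the source of the completeness of the model. This is not available here. Instead we attach finite dimensional vector spaces to entire leaves. Their dimensions are semicontinuous, hence constant because the foliations are minimal. This gives Theorem 3 and shows that the leaves embed properly in affine spaces (Sections 2 and 3). Theorem 1 follows in Section 4. For Theorem 2 we have to exclude that the space of stable leaves maps to a flag manifold. This is done in Section 5 by a Cauchy sequence argument, in the spirit of Brin {\bf [Br]}, in which the Multiplicative Ergodic Theorem takes the place of pinching.

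\head{2. Preliminaries.\\ 2.1. Notations and Gromov's theorem.}

A {\it geometric structure} $\sigma$ of order $r$ is a $C^\infty$ equivariant map from the bundle of $r$-frames of $M$ to a smooth real algebraic variety, on which the group of $r$-jets acts algebraically. It is {\it rigid} if, for some $k\geq r$, every $(k+1)$-jet of isometry fixing a point is determined by its $k$-jet. A {\it Killing field} is a vector field whose local flow preserves $\sigma$. A rigid structure together with a $C^\infty$ distribution is again a rigid structure. We use the following form of the open-dense orbit theorem (see {\bf [Gr]}, {\bf [Be]} and {\bf [Fe2]}).

\stat{Gromov's theorem.}{Suppose that the automorphism group of a rigid geometric structure has a dense orbit. Then at every point $x$ of an open dense set,\\
(G1) the germs of Killing fields span $T_xM$;\\
(G2) the germs of isometries fixing $x$ form a Lie group with finitely many components, whose Lie algebra consists of the germs of Killing fields vanishing at $x$.}

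Until the end of Section 5, $\phi_t$ is a transitive Anosov system preserving a rigid structure $\sigma$. Put $m=\dim M$. Let $\tM$ be the universal cover, $\Gamma$ its deck group, and $\Pi\supseteq\Gamma$ the group of all lifts of the maps $\phi_t$. We fix an adapted Riemannian metric and lift everything to $\tM$. The strong leaves are denoted by $W^\pm(x)$, their intrinsic distances by $d^\pm$, and their open balls by $W^\pm_\epsilon(x)$. For a diffeomorphism, ``weak leaf'' means the same as ``strong leaf''.

By transitivity, the periodic points are dense and every weak leaf is dense in $M$. We shall often use the following consequence.

\stat{(M)}{A semicontinuous $\Gamma$-invariant function $\tM\to\Z$, which is constant on each weak unstable leaf (or on each weak stable leaf), is constant.}

Our reference for algebraic groups is {\bf [Bo]}. Recall that the orbits of the identity component of a real algebraic group are locally closed, with boundary of smaller dimension, and that the orbits of a real unipotent algebraic group in a vector space are Zariski closed.

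\stat{Lemma 2.1.1.}{There is a linear connection $\nabla$ on the jet bundle $J^kTM$, such that $j^kY$ is parallel for every local Killing field $Y$.}

\pf The Killing equation is linear of order $r$. Its prolongation to order $k+1$ is a morphism of vector bundles $\Lambda:J^{k+1}TM\to\mathcal V$, with $\Lambda(j^{k+1}Y)=0$ for every Killing field $Y$. By rigidity, $\Lambda$ is injective on $S^{k+1}T^*M\otimes TM$. Let $\Lambda'$ be a smooth left inverse of this restriction. The kernel of $\Lambda'\Lambda$ is the image of a splitting $J^kTM\to J^{k+1}TM\subseteq J^1(J^kTM)$. This splitting is a connection, and it sends $j^kY$ to $j^{k+1}Y$.\fin

\head{2.2. Proof of Theorem 3.}

Let $\Omega\subseteq M$ be the set of all points where (G1) holds. It is open, dense and invariant. Let $\g$ be the Lie algebra of the Killing fields defined on all of $\tM$. It has finite dimension by Lemma 2.1.1. For analytic structures, the next lemma is a case of the theorems of Nomizu and Amores (see {\bf [Am]}).

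\stat{Lemma 2.2.1.}{Every germ of Killing field at a point of $\tM$ lying over $\Omega$ is the germ of an element of $\g$.}

\pf Choose a periodic point in $\Omega$, and let $\mathcal W^+$ and $\mathcal W^-$ be its weak leaves. They are dense in $M$ and contained in $\Omega$. In particular $\Omega$ is connected. Nearby points of $\Omega$ are locally isometric, so the space of germs of Killing fields has constant dimension on $\Omega$. Hence the $k$-jets of these germs form a parallel subbundle $\mathcal K$ of $J^kTM|_\Omega$.

For nearby points $x,y$, let $\tau_{xy}$ be the $\nabla$-parallel transport along the Riemannian segment from $x$ to $y$. If $x\in\mathcal W^+$ and $y\in\mathcal W^-$, the local product structure gives a path from $x$ to $y$ in $\mathcal W^+\cup\mathcal W^-\subseteq\Omega$, of length $O(d(x,y))$. The holonomy of $\nabla$ around a loop of length $l$ is ${\rm Id}+O(l^2)$. Therefore
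$${\rm dist}(\mathcal K_y,\ \tau_{xy}\mathcal K_x)\leq C\,d(x,y)^2 .$$
By density this holds for all nearby $x,y\in\Omega$. So $\mathcal K$ extends continuously to $M$, and the extension satisfies the same inequality. Thus it is differentiable with zero covariant derivative, i.e. it is a smooth parallel subbundle.

The curvature of $\nabla$ vanishes on $\mathcal K$ over $\Omega$, hence over $M$. So the lift of $\mathcal K$ to $\tM$ is spanned by global parallel sections. The vector field underlying such a section is Killing over $\Omega$, and then everywhere by density.\fin

Let $\fl$ be any finite dimensional $\Pi$-invariant space of $C^\infty$ vector fields on $\tM$. Then $\Pi$ acts on $V=\wedge^m\fl^*$. Using the Riemannian volume form of $\tM$, define $\iota_x\in V$ by
$$\iota_x(Y_1,\dots,Y_m)={\rm vol}_x(Y_1(x),\dots,Y_m(x)).$$
Thus $\iota_x\neq0$ iff $\fl$ spans $T_x\tM$. Let $J_t>0$ be the Jacobian of $\phi_t$. For $y\in W^+(x)$, put
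$$F_x(y)=\Big(\lim_{t\to+\infty}\frac{J_{-t}(y)}{J_{-t}(x)}\Big)\,\iota_y .$$
The limit is positive, and the convergence is uniform when $d^+(x,y)$ is bounded. If $\pi\in\Pi$ lifts $\phi_t$, the chain rule gives
$$\pi\cdot F_x(y)=\pm J_t(x)^{-1}F_{\pi x}(\pi y), \eqno(1)$$
where the sign depends only on $\pi$. Define two subspaces of $V$,
$$A^+(x)={\rm span}\{F_x(y)\mid y\in W^+(x)\},\qquad B^+(x)={\rm span}\{F_x(y)-F_x(z)\mid y,z\in W^+(x)\}.$$
They depend only on the leaf $W^+(x)$, they are $\Pi$-equivariant, and $A^+(x)=\R\iota_x+B^+(x)$. Reversing time, we define $A^-(x)$ and $B^-(x)$.

\stat{Lemma 2.2.2.}{If $\fl$ spans the tangent space at one point, then it does so at every point. In this case $A^\pm$ and $B^\pm$ are continuous, and $A^\pm(x)=\R\iota_x\oplus B^\pm(x)$.}

\pf The dimensions of $A^+$ and $B^+$ are lower semicontinuous. By (M) they are constant, so $A^+$ and $B^+$ are continuous.

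The set where $\iota\neq0$ is open, so it contains a point $p$ fixed by a lift $g$ of some $\phi_T$ with $T>0$. By (1), $\iota_p$ is an eigenvector of $g$, with an eigenvalue $\kappa$, and for $y\in W^+(p)$,
$$\kappa^{j}g^{-j}\cdot(F_p(y)-\iota_p)=F_p(g^{-j}y)-\iota_p\xrightarrow[j\to+\infty]{}0 .$$
So $\kappa^jg^{-j}$ tends to zero on $B^+(p)$ and fixes $\iota_p$. Hence $\iota_p\notin B^+(p)$. Thus $\dim A^+=\dim B^++1$ at $p$, and therefore at every point. It follows that $\iota_x\notin B^+(x)$ for all $x$, and in particular $\iota_x\neq0$. The same proof applies to $A^-$ and $B^-$.\fin

By Lemma 2.2.1 we can take $\fl=\g$. So $\Omega=M$, and Theorem 3 is proved. In particular (G2) holds at every point.

\head{3. The homogeneous model of a diffeomorphism.\\ 3.1. Developing maps.}

In Sections 3, 4 and 5 the system is a diffeomorphism $f$, and $\iota$, $V$, $A^\pm$, $B^\pm$ refer to the space $\g$. Denote by $\rho:\Pi\to{\rm Aut}(\g)$ the natural action. Let $\mathbf G$ be the Zariski identity component of the Zariski closure of $\rho(\Pi)$, and let $G$ be the identity component of $\mathbf G(\R)$.

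We treat two situations at the same time. Either $D=0$, or $D=E^-$ is $C^\infty$ and has been included in $\sigma$. Define a map from $\tM$ to a Grassmannian of $\g$ by
$$\delta(x)=\{Y\in\g\mid Y(x)\in D_x\}.$$
It is smooth and $\rho$-equivariant. Each $\delta(x)$ is a subalgebra, since $\g$ preserves the integrable distribution $D$. When $D=0$, the Pl\"ucker embedding identifies $\delta(x)$ with $[\iota_x]\in\PP(V)$.

\stat{Lemma 3.1.1.}{The map $\delta$ is a submersion from $\tM$ into a single $G$-orbit $\Y$, and the kernel of its differential is $D$.}

\pf If $\psi_s$ is the local flow of $Y\in\g$, then $\delta(\psi_sx)=e^{-s\,{\rm ad}Y}\delta(x)$. So $\delta$ has constant rank $d$, and $Y(x)$ is in the kernel of its differential iff $Y$ normalizes $\delta(x)$.

Let $p$ be fixed by a lift $g$ of a positive power of $f$. Let $\g_p\subseteq\g$ consist of the fields vanishing at $p$. By (G2), some power of $D_pg$ lies in the connected group generated by the linear parts of $\g_p$. This power is hyperbolic. So $\g_p$ annihilates no nonzero vector of $T_p\tM/D_p$, and no nonzero covector at $p$. If $Y$ normalizes $\delta(p)$, then $[\g_p,Y](p)\subseteq D_p$, and the first property gives $Y(p)\in D_p$. So the kernel is $D$.

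The second property shows that $[\g,\g]$ spans $T_p\tM$. By Lemma 2.2.2 it spans every tangent space. Now ${\rm ad}[\g,\g]$ is the Lie algebra of a connected algebraic group, by Chevalley's theorem on derived algebras. So $\delta(\tM)$ is open in the set of real points of an orbit of this group. Hence the Zariski closure $\mathbf Y$ of $\delta(\tM)$ is irreducible of dimension $d$, and $\delta(\tM)$ is open in its smooth real locus. The group $\mathbf G$ preserves $\mathbf Y$. If $\Pi x$ is dense in $\tM$, then $\mathbf G\,\delta(x)$ is Zariski dense in $\mathbf Y$, so the orbit $G\,\delta(x)$ has dimension $d$.

It remains to see that $G\,\delta(x)$ has dimension $d$ for every $x$, since $\tM$ is connected. If $D=0$, we pull back the Lie algebra of $G$ by the local diffeomorphism $\delta$ and apply Lemma 2.2.2. If $D=E^-$, we apply (M) to $\dim G\,\delta(x)$.\fin

Fix a point $p\in\tM$ and a lift $g$ of a positive power of $f$, such that $gp=p$ and $\rho(g)\in G$. We replace $\Gamma$ by its finite index subgroup $\Gamma\cap\rho^{-1}(G)$, and $f$ by the map induced by $g$. This changes neither $\tM$, $\g$, $G$ nor $\delta$, and the new diffeomorphism is still transitive. So we shall suppose that
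$$\Pi=\Gamma\rtimes\langle g\rangle,\qquad \rho(\Pi)\subseteq G .$$
Put $o=\delta(p)$. From now on $\fl$ denotes the Lie algebra of $G$. Write $\fl=\fl^+\oplus\fl^0\oplus\fl^-$, according as the eigenvalues of ${\rm Ad}\rho(g)$ have modulus $>1$, $=1$ or $<1$. Let $G^+,G^0,G^-$ be the corresponding connected subgroups. The groups $G^\pm$ are unipotent, and $G^0$ normalizes them. Since $\rho(g)$ is hyperbolic on $T_o\Y$, the group $G^0$ fixes $o$. We denote by $R$ the unipotent radical of $G$.

\head{3.2. Properness of the leaves.}

Fix a compact set $K\subseteq\tM$ with $\Gamma K=\tM$, and a word length $|\cdot|$ on $\Pi$. For $x\in\tM$, define
$$|x|=\min\{|\pi|\ :\ \pi\in\Pi,\ \pi x\in K\}.$$
This function is bounded on compact sets. Note that $\pi$ is $C^{|\pi|}$-Lipschitz on $\tM$ and that $\|\rho(\pi)\|\leq C^{|\pi|}$, for a suitable constant $C$.

\stat{Lemma 3.2.1.}{(i) The map $[\iota]$ sends $W^\pm(x)$ injectively onto a closed subset of the affine space $\PP(A^\pm(x))\setminus\PP(B^\pm(x))$.\\
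(ii) There is $C>1$ such that, if $x'\in W^-(x)$ and $|x|,|x'|\leq n$, then $d^-(x,x')\leq C^{n+1}$. In particular the relation $x'\in W^-(x)$ is closed in $\tM\times\tM$.}

\pf We treat the stable leaves. By Lemma 2.2.2, the spaces ${\rm Hom}(\R\iota_x,B^-(x))$ form a continuous vector bundle over $M$, on which $f$ acts. Give it a continuous norm. For $y\in W^-(x)$, let $e(x,y)$ be the element whose graph is the line $\R\iota_y$. These elements span the fibre over $x$, and their forward iterates $e(g^jx,g^jy)$ tend to zero. By Lemma A in the appendix, the bundle is uniformly contracted.

By Lemma 3.1.1, $[\iota]$ is an immersion. So for small $\epsilon$, the norm of $e(x,y)$ is bounded below when $d^-(x,y)$ is comparable to $\epsilon$. We can iterate any two distinct points of a leaf, forward or backward, until they reach such a distance. This shows that $e(x,y)\neq0$ for $y\neq x$, and that
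$$\|e(x,y)\|\geq c\,d^-(x,y)^{\alpha}\quad\hbox{whenever } d^-(x,y)\geq\epsilon, \eqno(2)$$
with constants $c,\alpha>0$. This proves (i).

For (ii), choose $\pi$ with $|\pi|\leq n$ and $\pi x\in K$. Then $|\pi x'|\leq2n$. For $z\in K$, the angle between $\iota_z$ and $B^-(z)$ is bounded below. So the angle between $\iota_{\pi x'}$ and $B^-(\pi x')=B^-(\pi x)$ is at least $C_1^{-n-1}$. Hence $\|e(\pi x,\pi x')\|\leq C_2^{n+1}$. We conclude by (2) and by the Lipschitz bound on $\pi^{-1}$.\fin

\head{4. The case of a fundamental group without free subgroups.\\ 4.1. Preparations.}

In this section $D=0$. So $\delta=[\iota]:\tM\to\Y$ is a local diffeomorphism. Put $L^\pm=G^\pm o$.

\stat{Lemma 4.1.1.}{For every $x\in\tM$, $\delta$ maps $W^\pm(x)$ diffeomorphically onto a translate $aL^\pm$, where $a\in G$ can be chosen locally as a continuous function of $x$. Moreover $L^+\cap L^-=\{o\}$, and this intersection is transversal.}

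\pf We consider the stable leaves. Conjugation by $\rho(g)$ contracts $G^-$, and $\fl^-$ is mapped onto the stable subspace of $T_o\Y$. So the points $uo$, with $u\in G^-$ near the identity, fill the image of a neighborhood of $p$ in $W^-(p)$. Applying $g^{-j}$, we get $\delta(W^-(p))=L^-$.

Let $\kappa$ be the eigenvalue of $g$ on $\iota_p$. Let $V^<$ and $V^>$ be the sums of the generalized eigenspaces of $g$ for the eigenvalues of modulus $<|\kappa|$ and $>|\kappa|$. Then $G^-\iota_p\subseteq\iota_p+V^<$ and $G^+\iota_p\subseteq\iota_p+V^>$, which gives the last assertion. By the proof of Lemma 2.2.2, we have $B^-(p)=A^-(p)\cap V^<$. So the Zariski closed set $G^-\iota_p$ lies in $\iota_p+B^-(p)$.

Let $I_n(x)$ be the space of homogeneous polynomials of degree $n$ vanishing on $\delta(W^-(x))$. By the previous paragraph, we can fix $n$ so that $L^-$ is the zero set of $I_n(p)$ with $\PP(B^-(p))$ removed. By (M), $I_n(x)$ has constant dimension, so it is continuous in $x$. Thus
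$$\Theta(x)=(I_n(x),B^-(x))$$
is a continuous equivariant map into a product of Grassmannians, constant on stable leaves. Again by (M), the orbits $G\,\Theta(x)$ all have the same dimension. Since $\Gamma W^-(p)$ is dense, they all lie in the closure of $G\,\Theta(p)$. Hence they are equal to it. So $\Theta(x)=a\Theta(p)$, with $a$ locally continuous in $x$.

It follows that $\delta(W^-(x))\subseteq aL^-\subseteq\PP(A^-(x))\setminus\PP(B^-(x))$. The subset $\delta(W^-(x))$ is open in $aL^-$ because the dimensions agree, and it is closed by Lemma 3.2.1. So it is $aL^-$. Injectivity also comes from Lemma 3.2.1.\fin

\head{4.2. Proof of Theorem 1.}

Suppose that $\Gamma$ contains no free group of rank two. By the Tits alternative {\bf [Ti]}, $\rho(\Gamma)$ is virtually solvable. So $\mathbf G$ is solvable.

\stat{Lemma 4.2.1.}{In $\tM$, each stable leaf meets each unstable leaf exactly once, and $\delta$ is injective.}

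\pf Since $G/R$ is Abelian, we have $G^\pm\subseteq R$ and $G=RG^0$. An induction on the descending central series of $R$ gives $R\subseteq G^+G^-G^0$. So $G=G^+G^-G^0$, and every translate of $L^-$ has the form $uL^-$ with $u\in G^+$. Now $L^+\cap uL^-=u(L^+\cap L^-)$. We deduce that any translate of $L^+$ meets any translate of $L^-$ in exactly one point, and transversally.

Fix an unstable leaf $W$. For $x\in\tM$, let $y(x)$ be the point of $W$ which is sent by $\delta$ to $\delta(W)\cap\delta(W^-(x))$. It is continuous in $x$, by Lemma 4.1.1. The leaf $W^-(x)$ can meet $W$ only at $y(x)$. The set of $x$ such that $W^-(x)$ meets $W$ is nonempty and open. It is closed by Lemma 3.2.1(ii). So it is $\tM$.

Suppose that $\delta(x)=\delta(x')$, and let $y=W^+(x)\cap W^-(x')$. The images of these two leaves meet only once, so $\delta(y)=\delta(x)=\delta(x')$. Since $\delta$ is injective on each leaf, $x=y=x'$.\fin

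Thus $\tM$ is homeomorphic to $W^+(p)\times W^-(p)\cong\R^m$. Also $\Gamma$ acts freely and properly on the open subset $\delta(\tM)$ of $\Y$. So $\rho$ embeds $\Gamma$ as a discrete subgroup of the connected solvable Lie group $G$. Such a subgroup is polycyclic (see Chapter III of {\bf [Ra]}). We now use the following theorem of Hirsch {\bf [Hi]}:

\smallskip
{\it If $\pi_1(M)$ is virtually polycyclic and $\tM$ has finite dimensional rational homology, then the action of an Anosov diffeomorphism on $H^1(M,\R)$ has no root of unity as an eigenvalue.}
\smallskip

It shows that $\Gamma/[\Pi,\Pi]=H_1(M,\Z)/(f_*-1)H_1(M,\Z)$ is finite. Put $\Gamma_0=[\Pi,\Pi]$. Then $\rho(\Gamma_0)$ is a discrete subgroup of $R$, so it is a cocompact lattice in its Zariski closure $N$ (see Chapter II of {\bf [Ra]}). The closed manifolds $\Gamma_0\backslash\tM$ and $\rho(\Gamma_0)\backslash N$ are aspherical and have the same fundamental group. Hence $\dim N=m$.

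The group $N$ is normal in $G$. The algebra $\fl$ is the sum of the Lie algebra of $N$ and that of the Zariski closure of $\langle\rho(g)\rangle$, and the latter group fixes $o$. So $No$ is open in $\Y$. By normality all $N$-orbits are open, i.e. $N$ is transitive on $\Y$. Its stabilizers are zero dimensional unipotent algebraic groups, hence trivial. So we identify $\Y$ with $N$. The map $\delta$ induces a local diffeomorphism between the two closed manifolds above, so it is onto. Thus $\delta:\tM\to N$ is a diffeomorphism.

Finally we return to the original manifold and diffeomorphism. The group $N$ is the identity component of the Zariski closure of $\rho(\pi_1(M))$, so it is normalized by every deck transformation and by every lift of $f$. A diffeomorphism of $N$ which normalizes the left translations is affine. Therefore $M$ is an infranilmanifold, and $f$ is an affine map of it. Theorem 1 is proved.

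\head{5. The case of one smooth distribution.\\ 5.1. Preparations.}

We turn to Theorem 2. Replacing $f$ by $f^{-1}$ if necessary, we suppose that $E^-$ is $C^\infty$. We include it in $\sigma$ and take $D=E^-$. So $\delta:\tM\to\Y$ is constant on stable leaves, and is a local diffeomorphism on each unstable leaf. By Theorem 1, it is enough to show that $\Gamma$ is virtually solvable.

Let $P$ be the stabilizer of $o$ in $G$. Since $\rho(g)$ expands $T_o\Y$, the Lie algebra of $P$ contains $\fl^0\oplus\fl^-$. So the Lie algebra of $PR$ is parabolic. Let $Q$ be its normalizer in $G$. Then $\F=G/Q$ is a compact connected flag manifold, and the components of the fibres of $\Y\to\F$ are the $R$-orbits. Two points of a given compact subset of $\Y$ which lie in the same $R$-orbit differ by an element of a fixed compact subset of $R$.

Let $\zeta:\tM\to\F$ be the composition of $\delta$ with $\Y\to\F$, and put
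$$O(x)=\zeta(W^+(x)).$$
Since $\zeta$ is a submersion on each unstable leaf, the set $\{(x,\xi)\mid\xi\in O(x)\}$ is open.

A {\it past} of $x$ is a sequence $\pi_j\in\Gamma g^{-j}$ such that $\pi_jx\in K$. The elements $\pi_{j+1}\pi_j^{-1}$ belong to the finite set
$$\mathcal B=\{b\in\Gamma g^{-1}\mid bK\cap K\neq\emptyset\}.$$
There is $\epsilon_0>0$ such that $O(z)$ contains the $\epsilon_0$-ball around $\zeta(z)$, for every $z\in K$. So the three following conditions are equivalent:
$$\xi\in O(x);\qquad d(\rho(\pi_j)\xi,\zeta(\pi_jx))\to0;\qquad d(\rho(\pi_j)\xi,\zeta(\pi_jx))<\epsilon_0\ \hbox{for some }j. \eqno(3)$$

\stat{Lemma 5.1.1.}{(i) The map $\delta$ is injective on $W^+(x)$, and $\delta(W^+(x))$ is $R$-invariant. So the conditions $r\cdot x\in W^+(x)$ and $\delta(r\cdot x)=r\delta(x)$ define a continuous action of $R$ on $\tM$.\\
(ii) This action sends stable leaves to stable leaves. Its orbits are the fibres of $\zeta$ in the unstable leaves.\\
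(iii) If $x$ stays in a compact set, then $|r\cdot x|\leq C\log(2+\|r\|)$.}

\pf Backward iteration brings any two points of $W^+(x)$ into a small plaque, on which $\delta$ is injective. So $\delta$ is injective on $W^+(x)$.

View a point $y\in\Y$ as a line in the Pl\"ucker space, and let $B_y$ be the span of the vectors $rv-v$, with $r\in R$ and $v\in y$. Since $R$ is unipotent, $y\cap B_y=0$. The spaces ${\rm Hom}(\delta(x),B_{\delta(x)})$ form a vector bundle over $M$, on which $f$ acts. The element $v\mapsto rv-v$ of this bundle has graph $r\delta(x)$. If $r$ is near the identity, then $r\delta(x)\in\delta(W^+(x))$, so the backward iterates of this element tend to zero. Such elements span the fibre. By Lemma A, the bundle is uniformly contracted by $f^{-1}$.

Now let $r\in R$ be arbitrary, and let $(\pi_j)$ be a past of $x$. We deduce that for $j\geq C'\log(2+\|r\|)$, the point $\rho(\pi_j)r\delta(x)$ of $\Y$ is so close to $\delta(\pi_jx)$ that it belongs to $\delta(W^+_1(\pi_jx))$. The constant $C'$ is uniform for $x$ in a compact set. This gives the invariance in (i). It also gives (iii), because $|\pi_j|=O(j)$. The continuity of the action comes from that of the unstable foliation.

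A connected set on which $\delta$ is constant lies in a stable leaf. This proves the first part of (ii). If two points of an unstable leaf have the same image by $\zeta$, then after backward iteration their images by $\delta$ are nearby points of one fibre of $\Y\to\F$. So they are in the same $R$-orbit.\fin

For $x\in\tM$, put $Z(x)=R\cdot W^-(x)$. These sets form a $\Pi$-invariant partition of $\tM$, and $\zeta$ is constant on each of them. Since $r\cdot x$ depends on $r$ only through $r\delta(x)$, we have
$$x'\in Z(x)\ \hbox{ and }\ \delta(x')=\delta(x)\quad\Longrightarrow\quad x'\in W^-(x). \eqno(4)$$
If $x'\in Z(x)$ and both points lie in a given compact set, then $x'\in r\cdot W^-(x)$ for some $r$ in a fixed compact subset of $R$. So by Lemma 3.2.1(ii), {\it the relation $x'\in Z(x)$ is closed}.

\stat{Lemma 5.1.2.}{(i) Each $O(x)$ contains a dense Zariski open subset of $\F$.\\
(ii) For every compact set $K_1\subseteq\tM$, there is a compact set $K'\subseteq\tM$ with the following property. For all $x\in K_1$ and $\xi\in\F$, there are $z\in W^-_1(x)$ and $u\in W^+(z)\cap K'$ with $\zeta(u)=\xi$.}

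\pf (i) Embed $\F$ equivariantly in the projective space of a representation of $\mathbf G$ which it spans. Let $(\pi_j)$ be a past of $x$. Along a subsequence, $\zeta(\pi_jx)$ tends to a point $\xi_\infty$, and the operators $\rho(\pi_j)/\|\rho(\pi_j)\|$ of this representation tend to some $b\neq0$. By (3), $b$ maps every line of the open set $O(x)$ into the line $\xi_\infty$. Since $\F$ is connected and analytic, the image of $b$ is this line. Then by (3) again, $O(x)$ contains $\F\setminus\PP(\ker b)$.

(ii) For an open set $\mathcal U\subseteq\tM$, let $\mathbf Z(\mathcal U)\subseteq\mathbf G$ be the Zariski closure of
$$\{\rho(\pi)\mid \pi\in\Pi,\ \pi W^+(p)\cap\mathcal U\neq\emptyset\}.$$
By the Noetherian property, $\mathbf Z(\mathcal U)$ takes the same value $\mathbf Z(x)$ for all small neighborhoods $\mathcal U$ of $x$. The set $\mathbf Z(x)$ is nonempty and depends only on $W^+(x)$. We have $\mathbf Z(\pi x)=\rho(\pi)\mathbf Z(x)$, and $\mathbf Z(x')\subseteq\mathbf Z(x)$ for $x'$ near $x$. For such an $x'$, some translate $\gamma W^+(x)$ passes as close to $x'$ as we like. So
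$$\rho(\gamma)\mathbf Z(x)\subseteq\mathbf Z(x')\subseteq\mathbf Z(x).$$
An algebraic set cannot strictly contain a translate of itself. Hence $\mathbf Z$ is locally constant, and therefore constant. Its value is invariant under $\rho(\Pi)$, so it is $\mathbf G$.

Given $\xi$, part (i) shows that $a^{-1}\xi\in O(p)$ for all $a$ in a nonempty Zariski open subset of $G$. So there are leaves $\pi W^+(p)$ passing arbitrarily close to $x$, such that $\xi\in O(\pi p)$. This gives $z$ and $u$. For $(x',\xi')$ near $(x,\xi)$, we can take nearby points $z'$ and $u'$. We get $K'$ by the compactness of $K_1\times\F$.\fin

\head{5.2. $\dim\F>0$.}

We show that this case does not occur. For a compact set $K'\subseteq\tM$, let $\mathcal S(K')$ be the set of sequences $(b_j,z_j,u_j)_{j\geq0}$ in $\mathcal B\times K\times K'$ such that
$$z_{j+1}=b_jz_j,\qquad u_{j+1}\in Z(b_ju_j),\qquad \zeta(u_j)\notin O(z_j).$$
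These conditions are closed. So $\mathcal S(K')$ is compact, and it is invariant under the shift. The next two lemmas contradict each other when $\dim\F>0$.

\stat{Lemma 5.2.1.}{If $\dim\F>0$, then $\mathcal S(K')$ is nonempty for some $K'$.}

\pf We have $O(p)\neq\F$. Otherwise $\zeta$ would map a compact part of $W^+(p)$ onto $\F$, and also all its backward iterates, which shrink to $p$. Choose $\xi\notin O(p)$. By Lemma 5.1.2, there is a point $y$ such that $\zeta(y)=\xi$ and $W^+(y)$ meets $W^-(p)$. Consider
$$U=\{z\in W^-(p)\mid W^+(z)\hbox{ meets }Z(y)\}.$$
It is a nonempty open subset of $W^-(p)$, and $p\notin U$. If $z\in U$, then by Lemma 5.1.1(ii) every point of $W^+(z)\cap\zeta^{-1}(\xi)$ lies in $Z(y)$.

We claim that $\xi\notin O(z_*)$ for every $z_*\in\partial U$. Suppose that $y_*\in W^+(z_*)$ and $\zeta(y_*)=\xi$. The leaf $W^-(y_*)$ meets $W^+(z)$ for all $z$ near $z_*$, and so for some $z\in U$. Therefore $y_*\in Z(y)$. This means that $z_*\in U$, which is absurd.

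We now select a boundary point near which $U$ is thick at every scale. Define distances on $W^-(p)$ by $d_j(z,z')=d^-(g^{-j}z,g^{-j}z')$. There are constants $1<\lambda\leq\mu$ such that $\lambda d_j\leq d_{j+1}\leq\mu d_j$. For some $j_0$, there is a point $q_{j_0}\in U$ with $d_{j_0}(q_{j_0},\partial U)=1$. Suppose that $q_j\in U$ and $d_j(q_j,\partial U)=1$. Then $d_{j+1}(q_j,\partial U)\in[\lambda,\mu]$. On a shortest $d_{j+1}$-path from $q_j$ to $\partial U$, we find $q_{j+1}\in U$ such that
$$d_{j+1}(q_{j+1},\partial U)=1,\qquad d_{j+1}(q_j,q_{j+1})\leq\mu .$$
Summing a geometric series, we see that $q_j$ tends to a point $z_*\in\partial U$, and that $d_j(q_j,z_*)$ is bounded.

Let $(\pi_j)$ be a past of $z_*$. The points $\pi_jq_j$ stay in a compact set $K_1$. Apply Lemma 5.1.2(ii) to $\pi_jq_j$ and $\rho(\pi_j)\xi$, and call $u_j\in K'$ the resulting point. Then $\zeta(\pi_j^{-1}u_j)=\xi$. The unstable leaf of $\pi_j^{-1}u_j$ meets the open $d_j$-ball of radius $1$ around $q_j$, which is contained in $U$. So $\pi_j^{-1}u_j\in Z(y)$. Together with the claim, this shows that $(\pi_{j+1}\pi_j^{-1},\pi_jz_*,u_j)_{j\geq j_0}$ belongs to $\mathcal S(K')$.\fin

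Let $R=R_0\supseteq R_1\supseteq\dots\supseteq R_l=\{1\}$ be the descending central series of $R$, and put $V_i=R_i/R_{i+1}$. This is a vector space on which $G$ acts by conjugation, and $R$ acts trivially. For $w\in\Y$, let $V_i(w)\subseteq V_i$ be the image of the stabilizer of $w$ in $R_i$. This subspace depends only on the orbit $Rw$, and $V_i(aw)=aV_i(w)$ for $a\in G$. A sequence of nonnegative numbers is called {\it subexponential} if it is at most $e^{o(j)}$.

\stat{Lemma 5.2.2.}{For every $K'$, the set $\mathcal S(K')$ is empty.}

\pf Suppose the contrary. The spaces $\bigoplus_iV_i/V_i(\delta(u_0))$ form a vector bundle over $\mathcal S(K')$, and $\rho(b_0)$ defines a cocycle of isomorphisms over the shift. Let $(b_j,z_j,u_j)$ be a point given by Lemma B in the appendix. Put
$$\pi_j=b_{j-1}\cdots b_0,\qquad a_j=\rho(\pi_j),\qquad x_j=\pi_j^{-1}u_j,\qquad w_j=\delta(x_j).$$
Then $(\pi_j)$ is a past of $z_0$. All the $x_j$ lie in $Z(u_0)$, and the points $a_jw_j=\delta(u_j)$ stay in a compact set.

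We say that a sequence $(r_j)$ in $R$ is {\it tempered} if $\|a_jr_ja_j^{-1}\|$ is subexponential. Tempered sequences form a group, and $(r_{j+1})$ is tempered when $(r_j)$ is.

\smallskip
{\it Step 1. There is a tempered sequence $(s_j)$ such that $s_jw_j$ does not depend on $j$.}

We prove by induction on $i$ that there are tempered sequences $(s_j)$ in $R$ and $(r_j)$ in $R_i$, such that
$$s_{j+1}w_{j+1}=r_js_jw_j .$$
The case $i=l$ is our assertion. For $i=0$ we can take $s_j=1$, because $a_jw_j$ and $a_jw_{j+1}$ lie in the same $R$-orbit and stay in a compact set.

Suppose the statement true for $i$. Let $c_j$ be the class of $r_j$ in $V_i/V_i(w_0)$. By Lemma B, we can write $c_j=v_j-v_{j+1}$, where the $v_j$ are the classes of a tempered sequence $(t_j)$ in $R_i$. The sequence $r'_j=t_{j+1}r_jt_j^{-1}$ is tempered, and $r'_j$ sends $t_js_jw_j$ to $t_{j+1}s_{j+1}w_{j+1}$. Its image in $V_i$ lies in $V_i(w_0)=V_i(w_j)$. Since $a_jw_j$ stays in a compact set, this image is also that of a tempered sequence $(h_j)$ in $R_i$ with $h_jw_j=w_j$. The element $h'_j=(t_js_j)h_j(t_js_j)^{-1}$ has the same image in $V_i$, and fixes $t_js_jw_j$. So the sequences $(t_js_j)$ and $(r'_j{h'_j}^{-1})$ satisfy the statement for $i+1$.

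\smallskip
{\it Step 2. The points $x'_j=s_j\cdot x_j$ converge in $\tM$.}

By Step 1 and (4), they lie on a single stable leaf. We have $\pi_jx'_j=(a_js_ja_j^{-1})\cdot u_j$. So Lemma 5.1.1(iii) gives
$$|\pi_jx'_j|=o(j). \eqno(5)$$
Since $\pi_jx'_{j+1}=b_j^{-1}\pi_{j+1}x'_{j+1}$, we also have $|\pi_jx'_{j+1}|=o(j)$. By Lemma 3.2.1(ii), $d^-(\pi_jx'_j,\pi_jx'_{j+1})$ is subexponential. But $\pi_j^{-1}$ is a lift of $f^j$. So $d^-(x'_j,x'_{j+1})$ decreases exponentially, and $(x'_j)$ is a Cauchy sequence.

\smallskip
{\it Step 3. The contradiction.}

Put $\xi=\zeta(u_0)=\zeta(x'_j)$. By Step 2, there is a neighborhood $\mathcal N$ of $\xi$ contained in all the sets $\zeta(W^+_1(x'_j))$. The diameter of $\pi_jW^+_1(x'_j)$ decreases exponentially. By (5), we can bring the point $\pi_jx'_j$ into $K$ by an element of $\Pi$ whose Lipschitz constant on $\tM$, and that of its inverse on $\F$, are subexponential. Since $\zeta$ is Lipschitz near $K$, the diameter of $a_j\mathcal N$ tends to zero.

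By Lemma 5.1.2(i), $\mathcal N$ meets $O(z_0)$. Then (3) gives $d(a_j\xi,\zeta(\pi_jz_0))\to0$, and so $\xi\in O(z_0)$. This contradicts the definition of $\mathcal S(K')$.\fin

\head{5.3. $\dim\F=0$.}

Now $R$ is transitive on $\Y$, hence on each unstable leaf. So the sets $Z(x)$ are open, and there is only one of them. By (4), the fibres of $\delta:\tM\to\Y$ are exactly the stable leaves. The stable leaves of $M$ are simply connected, so $\Gamma$ acts freely on $\Y$.

The subspaces $V_i(w)$ no longer depend on $w$. So we get an algebraic representation $L$ of $\mathbf G$ on $\bigoplus_iV_i/V_i(o)$. Each projection
$$R_{i+1}\backslash\Y\longrightarrow R_i\backslash\Y$$
is a principal bundle with group $V_i/V_i(o)$, and an element $a\in G$ maps fibre to fibre affinely, with linear part given by $L(a)$. Going up this tower, we obtain two facts. If $\det(1-L(a))\neq0$, then $a$ has a fixed point in $\Y$. And the kernel of $L$ acts on $\Y$ through a solvable group.

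Let $\mathbf N$ be the Zariski identity component of the Zariski closure of $\rho(\Gamma)$, and put $\Gamma_0=\Gamma\cap\rho^{-1}(\mathbf N)$. This subgroup has finite index in $\Gamma$.

\stat{Lemma 5.3.1.}{The group $L(\mathbf N)$ is unipotent.}

\pf Fix $k\geq1$. If an element of $\Gamma g^k$ fixes a point of $\Y$, then it preserves and contracts a stable leaf, so it fixes a point of $\tM$. Since $f^k$ has finitely many fixed points, such elements fall into finitely many classes under conjugation by $\Gamma$.

Hence the function $n\mapsto\det(1-L(n\rho(g)^k))$ takes finitely many values on $\rho(\Gamma_0)$. So it is constant on the irreducible variety $\mathbf N$. It is nonzero at $n=1$, because the eigenvalues of $L(\rho(g))$ are those of $D_pg$ on $E^+$. Thus every element of $\Gamma_0g^k$ has a fixed point. The same argument, applied to the trace, now gives
$${\rm Tr}\,L(n)L(\rho(g))^k={\rm Tr}\,L(\rho(g))^k,\qquad n\in\mathbf N,\ k\geq1 .$$
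The identity is a linear combination of positive powers of the invertible operator $L(\rho(g))$. So ${\rm Tr}\,L(n)={\rm Tr}\,{\rm Id}$ for all $n\in\mathbf N$. Applying this to the powers of $n$, we see that $L(n)$ is unipotent.\fin

Therefore $\Gamma_0$ acts on $\Y$ through a solvable group. Since the action is free, $\Gamma_0$ is solvable. Theorem 2 now follows from Theorem 1.

\head{6. Geometric Anosov flows.\\ 6.1. Dimension five.}

Let $\phi_t$ be an Anosov flow of dimension five, with generator $X$, preserving a $C^\infty$ pseudo-Riemannian metric $h$. By invariance, $h(X,E^\pm)=0$ and $h(E^\pm,E^\pm)=0$. So $E=E^+\oplus E^-$ is the smooth bundle $X^\perp$, it has signature $(2,2)$, and $E^+$ and $E^-$ are isotropic planes in it.

The metric $h|_E$ descends to the local orbit spaces. Their Levi-Civita connections define a smooth $\phi_t$-invariant connection $\nabla$ on $E$. In a local orbit space, the weak unstable leaves become totally isotropic surfaces. If $Y_1,Y_2,Y_3$ are tangent to such a surface, the Koszul formula gives $h(\nabla_{Y_1}Y_2,Y_3)=0$. The tangent plane is its own orthogonal, so the surface is totally geodesic. The next lemma adapts the classical proof that geodesic foliations of codimension one are Lipschitz (see Zeghib {\bf [Ze]}).

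\stat{Lemma 6.1.1.}{The distribution $E^+$ is Lipschitz.}

\pf Take coordinates $z\in\R^2\times\R^2$ on a local orbit space, such that $E^+$ is the first factor at the origin. At each point $z$ near $0$, the isotropic planes near this factor are smoothly parametrized by one real number $b$. Let $b(z)$ be the parameter of $E^+_z$, with $b(0)=0$. The image of the plane $(z,b)$ by the exponential map is the graph of a function $v\mapsto\Phi(z,b,v)$, where $\Phi$ is smooth. Write
$$\Phi(z,b,v)-\Phi(z,b',v)=(b-b')\Psi(z,b,b',v).$$
The map $\Psi(0,0,0,\cdot)$ vanishes at $v=0$. Its derivative there is a nonzero tangent vector to the variety of isotropic planes, i.e. a nonzero skew-symmetric map $E^+\to(E^+)^*$. Since $\dim E^+=2$, it is invertible. So there are $r,c>0$ such that, for all small $(z,b,b')$, the map $\Psi(z,b,b',\cdot)$ has norm at least $c$ and degree $\pm1$ on the circle $|v|=r$.

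Let $C$ be a Lipschitz constant of $\Phi$ in $z$. Suppose that $c\,|b(z)-b(z')|>C|z-z'|$. Then the map $\Phi(z,b(z),\cdot)-\Phi(z',b(z'),\cdot)$ does not vanish on the circle, and has degree $\pm1$ there. So it vanishes inside the disc. This gives two plaques of the foliation which meet without being equal, which is impossible.\fin

By Rademacher's theorem, the formula $\beta(w;u,u')=h(\nabla_wu,u')$, with $w\in TM$ and $u,u'\in E^+$, defines almost everywhere a bounded $\phi_t$-invariant tensor. It is skew-symmetric in $(u,u')$. Iterating backward, we get $\beta(w;\cdot,\cdot)=0$ for $w\in\R X\oplus E^+$.

Let $(e_1,e_2)$ be a basis of $E^+$, and let $(e^1,e^2)$ be the $h$-dual basis of $E^-$. Then $\alpha(u)=\sum_i\beta(e^i;e_i,u)$ is a bounded invariant linear form on $E^+$, so it vanishes too. But
$$\alpha(e_2)=\beta(e^1;e_1,e_2),\qquad\alpha(e_1)=-\beta(e^2;e_1,e_2).$$
Hence $\beta=0$. Thus the Lipschitz subbundle $E^+$ is $\nabla$-parallel, and so it is $C^\infty$. The same is true for $E^-$. This proves Theorem 4(i).

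\head{6.2. Dimension seven.}

We modify the example of Tomter {\bf [To]} by changing the hyperbolic metric on its base. It is a fibrewise Anosov flow, of the kind considered in {\bf [BBGR]} and {\bf [Zh]}.

Let $\mathfrak o\subseteq M_2(\R)$ be an order in an indefinite quaternion division algebra over $\mathbb Q$. Let $\Delta\subseteq SL(2,\R)$ be a torsion-free subgroup of finite index of its units of norm one. It is a cocompact lattice. Using Fenchel--Nielsen coordinates, choose a deformation $\tau:\Delta\to PSL(2,\R)$ of this lattice for which the translation length $l'$ of some $\tau(\gamma_0)$ is larger than the translation length $l$ of $\gamma_0$. Put
$$M=\Delta\backslash\big(PSL(2,\R)\times M_2(\R)/\mathfrak o\big),\qquad\gamma(x,y)=(\tau(\gamma)x,\gamma y),$$
and $\phi_t(x,y)=(x\,{\rm diag}(e^{t/2},e^{-t/2}),y)$. This flow preserves the sum of the Killing form and of the quadratic form $\det$.

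It covers the geodesic flow of $\tau(\Delta)$, and it preserves the horizontal and vertical subbundles. For the undeformed lattice, the vertical bundle is uniformly hyperbolic. Its stable space at $x$ consists of the matrices whose image lies in the line $x^+\in\R\PP^1$, the forward endpoint of the geodesic defined by $x$. The geodesic flows of the two lattices are orbit equivalent, by a map which lifts to a $\Delta$-equivariant one. So the vertical bundle of $\phi_t$ is uniformly hyperbolic as well, and $\phi_t$ is a geometric Anosov flow.

Its vertical stable space at $x$ consists of the matrices with image in $\theta(x^+)$, where $\theta$ is the homeomorphism of $\R\PP^1$ such that $\theta\circ\tau(\gamma)=\gamma\circ\theta$. This homeomorphism conjugates a contraction of multiplier $e^{-l'}$ to one of multiplier $e^{-l}>e^{-l'}$. So it is not Lipschitz, and neither is $E^-$. This proves Theorem 4(ii).

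\head{7. Appendix.}

We record two standard facts. In both, $T$ is a continuous map of a nonempty compact metric space $S$ to itself, and it is covered by a continuous linear cocycle on a normed vector bundle of finite rank. We write $|v|_j$ for the norm of the $j$-th iterate of a vector $v$.

\stat{Lemma A.}{If $|v|_j\to0$ for every $v$, then $|v|_j\leq Ce^{-cj}|v|_0$ for some constants $C,c>0$.}

\pf For each unit vector $v$ there is $j$ with $|v|_j<1/2$, and this condition is open. By the compactness of the unit sphere bundle, $j$ can be chosen below a fixed bound. It remains to iterate.\fin

\stat{Lemma B.}{Suppose that the cocycle consists of isomorphisms. Then there is a point of $S$ whose fibre has the following property. For every sequence $(c_j)$ in this fibre with $|c_j|_j$ subexponential, there is a sequence $(v_j)$ such that $v_j-v_{j+1}=c_j$ and $|v_j|_j$ is subexponential.}

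\pf Choose a $T$-invariant probability measure. By the Multiplicative Ergodic Theorem, in the form given in {\bf [Ka]}, the fibre over almost every point has a Euclidean norm and a positive definite symmetric operator $\Lambda$ such that
$$|v|_j=e^{o(j)}\,\|\Lambda^jv\|,$$
uniformly in $v\neq0$. Fix such a point. Write $c_j=c_j^++c_j^-$, according as the eigenvalues of $\Lambda$ are $>1$ or $\leq1$, and put
$$v_j=\sum_{k\geq j}c_k^+-\sum_{k<j}c_k^- .$$
There is $\lambda>1$ such that $\|\Lambda^jc_k^+\|\leq\lambda^{j-k}e^{o(k)}$ for $k\geq j$. Also $\|\Lambda^jc_k^-\|\leq e^{o(k)}$ for $k<j$. So the series converges and $\|\Lambda^jv_j\|$ is subexponential.\fin

\head{References}

{\small
{\bf [Am]} A. M. Amores, Vector fields of a finite type $G$-structure, {\it J. Differential Geom.} 14 (1979) 1-6.

{\bf [BBGR]} T. Barthelm\'e, C. Bonatti, A. Gogolev and F. Rodriguez Hertz, Anomalous Anosov flows revisited, {\it Proc. London Math. Soc.} 122 (2021) 93-117.

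{\bf [Be]} Y. Benoist, Orbites des structures rigides (d'apr\`es M. Gromov), in {\it Integrable systems and foliations}, Progr. Math. 145, Birkh\"auser (1997) 1-17.

{\bf [BFL]} Y. Benoist, P. Foulon and F. Labourie, Flots d'Anosov \`a distributions stable et instable diff\'erentiables, {\it J. Amer. Math. Soc.} 5 (1992) 33-74.

{\bf [BL]} Y. Benoist and F. Labourie, Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables, {\it Invent. Math.} 111 (1993) 285-308.

{\bf [Bo]} A. Borel, {\it Linear algebraic groups}, second edition, Springer, 1991.

{\bf [Br]} M. Brin, Nonwandering points of Anosov diffeomorphisms, {\it Ast\'erisque} 49 (1977) 11-18.

{\bf [DG]} G. D'Ambra and M. Gromov, Lectures on transformation groups: geometry and dynamics, {\it Surveys in Differential Geometry} 1 (1991) 19-111.

{\bf [Fa1]} Y. Fang, Geometric Anosov flows of dimension five with smooth distributions, {\it J. Inst. Math. Jussieu} 4 (2005) 333-362; arXiv:math/0503189.

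{\bf [Fa2]} Y. Fang, Invariant rigid geometric structures and expanding maps, {\it Ergod. Th. and Dynam. Sys.} 32 (2012) 941-959.

{\bf [Fe1]} R. Feres, The invariant connection of a $\frac12$-pinched Anosov diffeomorphism and rigidity, {\it Pacific J. Math.} 171 (1995) 139-155.

{\bf [Fe2]} R. Feres, Rigid geometric structures and actions of semisimple Lie groups, in {\it Rigidit\'e, groupe fondamental et dynamique}, Panoramas et Synth\`eses 13 (2002) 121-167.

{\bf [Fk]} J. Franks, Anosov diffeomorphisms, {\it Proc. Symp. Pure Math.} XIV (1970) 61-93.

{\bf [Fr]} C. Frances, Variations on Gromov's open-dense orbit theorem, arXiv:1605.05755.

{\bf [Gr]} M. Gromov, Rigid transformations groups, in {\it G\'eom\'etrie diff\'erentielle}, Travaux en Cours 33, Hermann (1988) 65-139.

{\bf [Hi]} M. W. Hirsch, Anosov maps, polycyclic groups and homology, {\it Topology} 10 (1971) 177-183.

{\bf [Ka]} V. A. Kaimanovich, Lyapunov exponents, symmetric spaces and a multiplicative ergodic theorem for semisimple Lie groups, {\it J. Soviet Math.} 47 (1989) 2387-2398.

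{\bf [Ma]} A. Manning, There are no new Anosov diffeomorphisms on tori, {\it Amer. J. Math.} 96 (1974) 422-429.

{\bf [Ra]} M. S. Raghunathan, {\it Discrete subgroups of Lie groups}, Springer, 1972.

{\bf [Ti]} J. Tits, Free subgroups in linear groups, {\it J. Algebra} 20 (1972) 250-270.

{\bf [To]} P. Tomter, Anosov flows on infra-homogeneous spaces, {\it Proc. Symp. Pure Math.} XIV (1970) 299-327.

{\bf [Ze]} A. Zeghib, Geodesic foliations in Lorentz 3-manifolds, {\it Comment. Math. Helv.} 74 (1999) 1-21.

{\bf [Zh]} D. Zhang, Tomter's example revisited, arXiv:2608.11097.
}

\end{document}
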